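\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\real}{\mathbb{R}}

\begin{document}

\title{\bf Existence, uniqueness and multiplicity of blow-up profiles for the Keller--Segel system with porous medium diffusion}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the number of radially decreasing self-similar blow-up profiles of the system
$$
u_t=\nabla\cdot(u^{m-1}\nabla u-u\nabla v),\qquad -\Delta v=u,
$$
in every dimension $N\geq3$ and in the whole mass-supercritical range $1<m<2-2/N$. There is \emph{exactly one} profile if $m\geq m_s=2N/(N+2)$, and there are \emph{infinitely many} if $m_{JL}<m<m_s$, where $m_{JL}$ is an exponent of Joseph--Lundgren type. For $m\leq m_{JL}$ there is again exactly one, except on an explicit interval of exponents, non-empty if and only if $N\geq15$, where there is \emph{none}. We then prove that for $m\geq m_s$ the unique profile describes the singularity of \emph{every} radially non-increasing blow-up solution of finite mass, whereas on the exceptional interval every such solution blows up with type II rate.
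\end{abstract}

\section{Introduction}

This paper deals with the singularities of the parabolic-elliptic Keller--Segel system with porous medium diffusion
\begin{equation}\label{eq1}
u_t=\nabla\cdot(u^{m-1}\nabla u-u\nabla v),\qquad -\Delta v=u,\qquad (x,t)\in\real^N\times(0,T),
\end{equation}
under the standing assumption
\begin{equation}\label{range}
N\geq3,\qquad 1<m<m_c:=2-\frac2N.
\end{equation}
A dilation of $x$ turns the diffusion term into the customary $\Delta u^m$. Two further exponents come from the Lane--Emden equation with power $1/(m-1)$, which governs the steady states:
$$
m_s=\frac{2N}{N+2},\qquad
m_{JL}=\left\{\begin{array}{ll}2-\dfrac{4}{N-2\sqrt{N-1}}, & N\geq11,\\[3mm] 1, & 3\leq N\leq10.\end{array}\right.
$$

System \eqref{eq1} models chemotaxis with an anti-crowding effect, as well as a self-gravitating polytropic gas in the limit of strong friction. In the range \eqref{range} attraction beats diffusion at high densities, and sufficiently concentrated solutions blow up at a finite time $T$ \cite{Su06,BRB}. The blow-up is of type I if $(T-t)\|u(t)\|_\infty$ stays bounded, and of type II otherwise.

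The form of the singularity has been studied at both ends of the interval \eqref{range}. For $m=1$ there is an explicit self-similar solution \cite{BCKSV}, and there are infinitely many others if $3\leq N\leq9$ \cite{HMV,Se05,NWZ}. In these dimensions radially decreasing blow-up is of type I \cite{MS11} and asymptotically self-similar \cite{GMS}. Chabi and Souplet \cite{CS26} recently showed that the self-similar description holds in a full neighborhood of the singular point, and Xiong, Zhou and Mu \cite{XZM} extended this to nonlinear sensitivities, still with linear diffusion. For $m=m_c$ the scaling preserves the mass, and Blanchet and Lauren\c{c}ot \cite{BL12} constructed compactly supported self-similar solutions.

Inside the interval \eqref{range}, the formal and numerical studies of Chavanis and Sire \cite{CS04} and of Yao and Bertozzi \cite{YB13} predict a self-similar collapse without concentration of mass, leaving a singularity $|x|^{-2/(2-m)}$. As far as we know, the existence of the corresponding profile had not been proved for any $m$ in this range. We settle the existence question completely. We also confirm the prediction for all radially non-increasing solutions of finite mass when $m>m_{JL}$, and show that it fails for some exponents when $N\geq15$.

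\medskip

\noindent\textbf{Self-similar solutions.} We use throughout the constants
$$
c=2-m,\qquad \beta=\frac c2,\qquad \alpha=\frac2c,\qquad \nu=N-\alpha,\qquad \kappa=\beta\nu=N\beta-1,\qquad b=N+2-2\alpha .
$$
Condition \eqref{range} means $2<\alpha<N$. We look for solutions of the form
\begin{equation}\label{SSS}
u(x,t)=(T-t)^{-1}f(\xi),\qquad \xi=|x|(T-t)^{-\beta}.
\end{equation}
With $w(\xi)=\xi^{-N}\int_0^\xi s^{N-1}f(s)\,ds$, one integration of \eqref{eq1} gives
\begin{equation}\label{ODE}
f^{m-1}f'=\xi(\beta f-\kappa w-fw),\qquad \xi w'=f-Nw.
\end{equation}
By a \emph{profile} we mean a bounded, positive, non-increasing and non-constant solution $f$ of \eqref{ODE} on $[0,\infty)$. Positivity is no restriction: a compactly supported $f$ would give a mass proportional to $(T-t)^\kappa$, which is not conserved. The \emph{order} of a profile is the number of zeros of $\beta f-\kappa w$. Order zero means that the mass of \eqref{SSS} in every ball centered at the origin increases with time.

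\medskip

\noindent\textbf{Main results.} For $N\geq15$ put
$$
m_\pm=\frac{3N-4\pm\sqrt{N^2-16N+16}}{2N},
$$
and define the exceptional set $\mathcal G_N\subset(1,m_{JL}]$ by
$$
\mathcal G_N=\left\{\begin{array}{ll}\emptyset, & 3\leq N\leq14,\\ {[m_-,m_+]}, & 15\leq N\leq18,\\ {[m_-,m_{JL}]}, & N\geq19.\end{array}\right.
$$
For instance, $\mathcal G_{15}=[4/3,7/5]$ and $\mathcal G_{16}=[5/4,3/2]$.

\begin{theorem}[Existence, uniqueness and multiplicity]\label{th.exist}
Assume \eqref{range} and $m\notin\mathcal G_N$. Then there is exactly one profile of order zero. Moreover:
\begin{itemize}
\item if $m\geq m_s$ or $m\leq m_{JL}$, there is no other profile;
\item if $m_{JL}<m<m_s$, there is at least one profile of each order $j\geq1$.
\end{itemize}
Every profile satisfies $f(\xi)\sim C_f\,\xi^{-2/(2-m)}$ as $\xi\to\infty$, for some $C_f>0$.
\end{theorem}

The restriction on $m$ is sharp.

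\begin{theorem}[Non-existence]\label{th.non}
If $m\in\mathcal G_N$, there is no profile.
\end{theorem}

We next turn to general solutions. By a \emph{radially non-increasing blow-up solution} we mean a non-negative weak solution of \eqref{eq1}, with $\nabla u^m\in L^2_{\rm loc}$ and constant finite mass, which is radially symmetric and non-increasing in $|x|$, bounded for $t\leq T'$ whenever $T'<T$, and unbounded as $t\to T<\infty$. Radial monotonicity is inherited from the initial datum \cite[Theorem 4.2]{KY12}. Compactly supported solutions are allowed.

\begin{theorem}[Behavior at blow-up]\label{th.dyn}
Assume \eqref{range} and let $u$ be a radially non-increasing blow-up solution. Then either $(T-t)\|u(t)\|_\infty\to\infty$ as $t\to T$, or there is a profile $f$ such that
\begin{equation}\label{conv}
u(x,t)=\frac{1+o(1)}{T-t}\,f\left(\frac{|x|}{(T-t)^\beta}\right)\qquad\text{as }(x,t)\to(0,T).
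\end{equation}
Furthermore:
\begin{itemize}
\item if $m>m_{JL}$, then \eqref{conv} always holds;
\item if $m\geq m_s$, the profile in \eqref{conv} is the same for all solutions;
\item if $m\in\mathcal G_N$, the blow-up is always of type II.
\end{itemize}
\end{theorem}

In dimension three, the singularity is therefore universal in this class for $6/5\leq m<4/3$. Letting $t\to T$ in \eqref{conv} gives $u(x,T)\sim C_f|x|^{-2/(2-m)}$ as $x\to0$. We do not prove uniqueness within a given order $j\geq1$, and we do not treat non-monotone solutions. For $m\leq m_{JL}$ outside $\mathcal G_N$, we do not decide which alternative a given solution follows.

\medskip

\noindent\textbf{Organization of the paper.} In Section \ref{sec.syst} we turn \eqref{ODE} into a three-dimensional autonomous system. In Section \ref{sec.exist} we count oscillations of its orbits and obtain a profile at each jump of the count. This type of shooting was used for the semilinear heat equation by Lepin \cite{Le90}, whose critical exponent is the analogue of the threshold behind $\mathcal G_N$. Iagar and S\'anchez \cite{IS24} used it in a three-dimensional phase space, together with a region of no return, for the porous medium equation with a source. Uniqueness in order zero is proved in Section \ref{sec.uniq}, and the barriers excluding all other profiles are built in Section \ref{sec.non}. Section \ref{sec.dyn} contains the proof of Theorem \ref{th.dyn}. It adapts to degenerate diffusion a scheme of Giga, Mizoguchi and Senba \cite{GMS}, based on intersection comparison and spatial analyticity. The exclusion of type II blow-up by comparison with steady states goes back to Matano and Merle \cite{MM04}; see also \cite{MS11,CS26}.

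\section{The dynamical system. Steady states}\label{sec.syst}

We shall often use the identities
\begin{equation}\label{const}
(m-1)\alpha=\alpha-2=\nu-b,\qquad b+m\alpha=N,\qquad b-c\nu=(m-1)(N-2\alpha).
\end{equation}
For $a>0$, a contraction argument for
$$
f^m(\xi)=a^m+m\int_0^\xi s(\beta f-\kappa w-fw)\,ds,\qquad w(\xi)=\int_0^1s^{N-1}f(s\xi)\,ds
$$
gives a unique solution $(f_a,w_a)$ of \eqref{ODE} with $f_a(0)=a$. It is even and analytic near $\xi=0$, depends smoothly on $a$, and is continued as long as it is positive. We have $f_1\equiv1$ and
\begin{equation}\label{origin}
f_a=a-A\xi^2+O(\xi^4),\qquad w_a=\frac aN-\frac{A\xi^2}{N+2}+O(\xi^4),\qquad A=\frac{a^{2-m}(a-1)}{2N}.
\end{equation}
Thus profiles require $a>1$. For such $a$, let $(0,\xi_a)$ be the maximal interval on which $f_a>0$ and $f_a'<0$. On it $f_a<Nw_a$, so $w_a'<0$. We introduce there the variables
\begin{equation}\label{var}
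X=\frac fw-\nu,\qquad Y=\frac{wf'}{fw'}-1,\qquad Z=\beta\xi^2wf^{-m},\qquad \eta=\ln\xi,
\end{equation}
and the auxiliary quantities
$$
U=\nu+X=\frac fw,\quad D=\alpha-X=-\frac{\xi w'}w,\quad P=-\frac{\xi f'}f,\quad V=\xi^2wf^{1-m},\quad q=\frac{\beta X}f=\frac\beta w-\frac\kappa f .
$$
The functions $U,D,P,V,Z$ are positive, and the first equation in \eqref{ODE} reads
\begin{equation}\label{P}
P=D(1+Y)=V(1-q)=V-ZX .
\end{equation}
Dots denote derivatives in $\eta$. Logarithmic differentiation gives $\dot U=U(D-P)$, $\dot Z=Z(2-D+mP)$ and
\begin{equation}\label{V}
\dot V=V[2-D+(m-1)P]=V[cX+(m-1)DY].
\end{equation}
By \eqref{P}, $\dot P=P[2-D+(m-1)P]-ZD(X-\nu Y)$. We arrive at the system
\begin{equation}\label{syst}
\left\{\begin{array}{l}
\dot X=-UDY,\\
\dot Y=(1+Y)[cX-(b+mX)Y]-Z(X-\nu Y),\\
\dot Z=Z[2+D(m-1+mY)].
\end{array}\right.
\end{equation}
The \emph{orbit} of $f_a$ is the solution of \eqref{syst} so obtained for $\eta<\ln\xi_a$. By \eqref{origin},
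\begin{equation}\label{start}
(X,Y,Z)\to(\alpha,2/N,0),\qquad q\to1/a\qquad\text{as }\eta\to-\infty.
\end{equation}
We record two consequences of \eqref{syst} and of $f=\beta V/Z$:
\begin{equation}\label{flow}
\dot Y=X(c-Z)\ \text{ on }\{Y=0\},\qquad\qquad f-1=\beta D\left(\frac{1+Y}Z-1\right).
\end{equation}
The $Z$-axis is invariant, so our orbits never meet it. Hence all zeros of $X$ are simple.

\medskip

\noindent\textbf{Steady states.} The function $a^{-1}f_a(a^{-\beta}r)$ solves \eqref{ODE} with $\beta f-\kappa w$ multiplied by $1/a$. As $a\to\infty$ it converges to the solution of
$$
\Phi^{m-2}\Phi'=-rw_\Phi,\qquad rw_\Phi'=\Phi-Nw_\Phi,\qquad \Phi(0)=1,
$$
smoothly on compact subsets of $\{\Phi>0\}$. Consequently, after a translation in $\eta$, the orbit of $f_a$ converges locally uniformly to the orbit of \eqref{syst} in the plane $\{Z=0\}$ whose components $X,Y$ are computed from $\Phi$ by \eqref{var}.

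Up to a dilation, $\Phi^{m-1}$ is the regular radial solution of the Lane--Emden equation with power $1/(m-1)$. The following facts are classical; see \cite{JL73} and \cite[Section 9]{QS}.
\begin{itemize}
\item[(S1)] If $m>m_s$, then $\Phi$ vanishes at a finite radius, and we extend it by zero. If $m=m_s$, then $\Phi=(1+Cr^2)^{-(N+2)/2}$. In both cases $\Phi$ has finite mass and $\Phi/w_\Phi\to0$.
\item[(S2)] If $m<m_s$, then $\Phi$ is positive, $r^\alpha w_\Phi\to C_*>0$ and $(X,Y)\to(0,0)$ as $r\to\infty$.
\end{itemize}
In the plane $\{Z=0\}$, the eigenvalues of the linearization at the origin are $-\mu_1,-\mu_2$, where $\mu_1,\mu_2$ are the roots of
$$
p(\mu)=\mu^2-b\mu+2\nu .
$$
Its discriminant is $(N-2\alpha)^2-4(N-1)$, and $b>0$ if and only if $m<m_s$. So the origin is a stable focus for $m_{JL}<m<m_s$. For $m\leq m_{JL}$ it is a stable node, and we write $0<\mu_1\leq\mu_2$.

\begin{lemma}\label{lem.gap}
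We have $m\in\mathcal G_N$ if and only if $m\leq m_{JL}$ and $\mu_1\leq\alpha$.
\end{lemma}
\begin{proof}
For real roots, $\mu_1\leq\alpha$ means that $p(\alpha)\leq0$ or $\alpha\geq b/2$. Since $p(\alpha)=3\alpha^2-(N+4)\alpha+2N$, the first condition is equivalent to $N\geq15$ and $m\in[m_-,m_+]$. It forces the roots to be real and positive, hence $m\leq m_{JL}$. The second condition, together with $m\leq m_{JL}$, reads $(N+2)/4\leq\alpha\leq N/2-\sqrt{N-1}$. This interval is non-empty exactly for $N\geq19$, and then $p(\alpha)\leq0$ at its left endpoint.
\end{proof}

\section{Counting oscillations. Existence and multiplicity}\label{sec.exist}

We first describe how $f_a$ can fail to be a profile.

\begin{lemma}\label{lem.types}
If $\xi_a<\infty$, then one of the following holds.
\begin{itemize}
\item[(A)] $f_a(\xi_a)>0$, $X(\xi_a)>0$, and $q$ crosses the value $1$ transversally at $\xi_a$. The function $f_a$ then increases up to a point $\bar\xi>\xi_a$ where $f_a>Nw_a$.
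\item[(B)] $f_a\to0$, $X\to-\nu$ and $Y\to+\infty$ as $\xi\to\xi_a$.
\end{itemize}
In particular, $f_a$ is a profile if and only if $\xi_a=\infty$. In that case $f_a\to0$ at infinity.
\end{lemma}
\begin{proof}
Let $\xi_a<\infty$; note that $w(\xi_a)>0$. If $f\to0$ at $\xi_a$, then $X\to-\nu$ and $P\geq V\to\infty$, which is (B). Otherwise $P=0$ and $q=1$ at $\xi_a$. The identity $\dot q=\beta D/w-\kappa P/f$ gives $\dot q>0$ at $\xi_a$, and also afterwards as long as $f\leq Nw$. In that range $f(\xi_a)\leq f\leq Nw\leq a$, while $f^{m-1}f'=\xi fw(q-1)$ is eventually bounded below by a positive constant. So the range is bounded, and (A) holds.

Let now $\xi_a=\infty$ and $L=\lim f$. Then $w\to L/N$ and $f^{m-1}f'/\xi\to L(1-L)/N$, so $L\in\{0,1\}$. Suppose $L=1$, and set $\psi=f-1$, $\phi=w-1/N$. Then $0<\psi<N\phi$ and
$$
f^{m-1}\psi'=\xi\left[\frac\kappa N\psi-(\kappa+1)\phi-\psi\phi\right]\leq-\xi\phi .
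$$
Since $\xi^N\phi$ increases, integration over $(\xi,2\xi)$ yields $\psi(\xi)\geq C\xi^2\phi(\xi)$ with $C>0$. This contradicts $\psi<N\phi$ for large $\xi$.
\end{proof}

\begin{lemma}[No return]\label{lem.noret}
On the part of an orbit where $f<1$, neither of the regions $\{X>0>Y\}$ and $\{X<0<Y\}$ can be left, and $X$ vanishes at most once.
\end{lemma}
\begin{proof}
In both regions $|X|$ increases. If $Y=0$ and $f<1$, then \eqref{flow} gives $Z>1>c$, so $\dot Y$ has the sign of $-X$. This proves the first claim. Right after a zero of $X$, the orbit lies in one of the two regions.
\end{proof}

By these two lemmas, the number $n(a)$ of zeros of $X$ in $(0,\xi_a)$ is finite for every $a>1$. If $f_a$ is a profile, $n(a)$ is its order.

\begin{lemma}[Behavior at infinity]\label{lem.tail}
Every profile satisfies $f\sim C_f\xi^{-\alpha}$ with $C_f>0$. Hence $X\to0$, $Z\to\infty$ and $V\to V_\infty\in(0,\infty)$.
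\end{lemma}
\begin{proof}
Let $g=\xi^\alpha w$, so that $\dot g=Xg$. Eventually $X$ has a fixed sign. If $X>0$, then $q<1$ gives $X<\alpha f\to0$. Therefore $w$, $f$ and $X$ decay exponentially in $\eta$, and $g$ has a positive finite limit.

If $X<0$, then $g$ decreases, $f<\nu g\xi^{-\alpha}$, and $f^{m-1}f'\leq\beta\xi wX=\beta\xi^{2-\alpha}g'$. Integrating over $(\xi,2\xi)$ we get
$$
g(\xi)-g(2\xi)\leq C\xi^{\alpha-2}f^m(\xi)\leq C'\xi^{-\alpha}g(\xi),
$$
and iteration shows again that $g$ has a positive limit.

In both cases $\int_0^\xi s^{N-1}f\,ds\sim g(\infty)\xi^\nu$. Since $f$ is monotone, $f\sim\nu g(\infty)\xi^{-\alpha}$.
\end{proof}

We write $\Delta_d$ for the radial Laplacian in dimension $d$, and put
\begin{equation}\label{L}
\mathcal L=\Delta_{N+4}-\frac\kappa N\,\xi\partial_\xi,\qquad \lambda_0=1-\frac{2\kappa}N=m-1+\frac2N>0 .
\end{equation}
For $\lambda>0$, the regular solution $\zeta_\lambda$ of $\mathcal L\zeta+\lambda\zeta=0$, $\zeta(0)=1$, changes sign. Indeed, otherwise $\xi^{N+3}e^{-\kappa\xi^2/(2N)}\zeta_\lambda'$ would be negative and decreasing, forcing $\zeta_\lambda\to-\infty$.

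\begin{proposition}\label{prop.shoot}
If $j\geq0$ and $n(a)>j$ for some $a>1$, there is a profile of order $j$.
\end{proposition}
\begin{proof}
\textbf{Step 1: $n(a)=0$ for $a$ close to $1$.} The function $\phi=\partial_aw_a|_{a=1}$ solves $\Delta_{N+2}\phi-(\kappa/N)\xi\phi'+\phi=0$ with $\phi(0)=1/N$. Hence $-\phi'/\xi$ is a positive multiple of $\zeta_{\lambda_0}$, and $\phi'(R)>0$ for some $R$. For small $a-1>0$ we get $w_a'(R)>0$, so $\xi_a<R$. On $[0,R]$, $X$ is close to $\alpha$.

\textbf{Step 2: jumps of $n$.} Let $a'$ be close to $a$. In case (A), transversality and the simplicity of the zeros give $n(a')=n(a)$. In case (B), the orbit of $f_a$ has a point with $f<1$ and $X<0<Y$. Nearby orbits reach such a point after the same number of zeros, so $n(a')=n(a)$ by Lemma \ref{lem.noret}. If $f_a$ is a profile, choose a point beyond all zeros of $X$ where $f_a<1$. The same lemma gives $n(a')\in\{n(a),n(a)+1\}$.

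\textbf{Step 3: conclusion.} Let $a_j=\inf\{a>1:n(a)>j\}$. Then $a_j>1$ by Step 1, and $n(a_j)\leq j$ by Step 2. There are values arbitrarily close to $a_j$ with $n>j$. By Step 2 again, $f_{a_j}$ is a profile and $n(a_j)=j$.
\end{proof}

Along the orbit of $\Phi$, the function $X$ changes sign at least once if $m\geq m_s$, by (S1). It changes sign infinitely often if $m_{JL}<m<m_s$, since the origin is then a focus. Taking $a$ large in Proposition \ref{prop.shoot} proves \emph{all existence statements of Theorem \ref{th.exist} for $m>m_{JL}$.}

\section{Profiles of order zero. Uniqueness}\label{sec.uniq}

The \emph{first arc} of an orbit is its maximal initial part on which $X>0$.

\begin{lemma}\label{lem.arc}
If $f_a$ is a profile, then $Y>0$ on the first arc.
\end{lemma}
\begin{proof}
Suppose that $Y$ has a first zero $\eta'$ on this arc. By \eqref{flow}, $Z(\eta')\geq c$. Equality would give $\dot Y=0$ and $\ddot Y=-X\dot Z<0$, which is impossible at a first zero. So $Z(\eta')>c$, $Y$ becomes negative, and $X$ starts to increase. Since $X$ tends to zero at the end of the arc, $Y$ has a next zero $\eta''$ on it, and $Z(\eta'')\leq c$.

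By \eqref{flow}, $f(\eta'')>1$, so $f>1$ on $[\eta',\eta'']$. Also, the logarithmic derivative of $ZU$ is $2+(m-1)P>0$. Writing $s=-Y\geq0$, $\rho=1-s$ and $g=c+ms=2-m\rho$, we thus have on $[\eta',\eta'']$
\begin{equation}\label{arc1}
Z<\rho,\qquad ZU<cN,
\end{equation}
while \eqref{syst} gives
$$
\dot s=X(Z-\rho g)+s(\nu Z-b\rho),\qquad \dot Z=Z[2+D(1-g)].
$$

The function $K=Z-\rho g$ is positive at $\eta'$. We claim that it cannot vanish while $g<1$, that is, while $\rho>1/m$. Since $d(\rho g)/ds=2(1-g)$, at such a zero we would have
$$
\dot K=\rho\Big\{2g+(1-g)\big[gD-2s(g\nu-b)\big]\Big\}.
$$
Here $g\nu-b\leq(m-1)\alpha$ by \eqref{const}. From $D=N-U$, $Z=\rho g$ and \eqref{arc1},
$$
gD\geq N\left(g-\frac c\rho\right)=Ns\left(m-\frac c\rho\right)\geq m(m-1)\alpha s .
$$
The square bracket is therefore at least $-c\alpha(m-1)s=-2(m-1)s$. As $g>(m-1)s$, we get $\dot K>0$, which proves the claim.

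If $g$ reached $1$, the claim would give $Z\geq\rho$ at that point, contrary to \eqref{arc1}. Hence $g<1$ and $\dot Z>0$ on $[\eta',\eta'']$. This contradicts $Z(\eta')>c\geq Z(\eta'')$.
\end{proof}

The next step rests on the fact that the direction of the flow across the plane $\{X=\nu Y\}$ does not depend on $Z$. Indeed, $\Pi=X-\nu Y$ satisfies
\begin{equation}\label{Pi}
\dot\Pi=\frac{m+1}\nu\,UX(X-X_c)+(\nu Z+B)\Pi,\qquad X_c=\frac{p(\alpha)}{(m+1)\alpha},
\end{equation}
where $B$ is a polynomial in $(X,Y)$. To check this, put $Y=X/\nu$ in \eqref{syst}, which gives $\dot\Pi=UX[(m+1)X-(\alpha-b+c\nu)]/\nu$. We also note that $\dot q=\beta D\Pi/f$.

\begin{lemma}\label{lem.Pi}
If there is a profile of order zero, then $X_c>0$. Along its orbit $\Pi>0$, $V_\infty>\alpha$, and
\begin{equation}\label{Pilim}
\lim_{\eta\to\infty}\frac\Pi{X^2}=\frac{(m+1)X_c}{\nu(V_\infty-\alpha)} .
\end{equation}
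\end{lemma}
\begin{proof}
By Lemma \ref{lem.arc}, $Y>0$ everywhere, so $X$ decreases and $Z$ increases. Since $0<P\leq V$, Lemma \ref{lem.tail} shows that $Y$, $\Pi$ and $B$ are bounded. Integrating \eqref{Pi} from infinity,
\begin{equation}\label{Piint}
\Pi(\eta)=\frac{m+1}\nu\int_\eta^\infty UX(X_c-X)(s)\,\exp\left(-\int_\eta^s(\nu Z+B)\right)ds .
\end{equation}
If $X_c\leq0$, then $\Pi<0$ everywhere, whereas $\Pi(-\infty)=\alpha-2\nu/N>0$. So $X_c>0$. As long as $X\geq X_c$, equation \eqref{Pi} preserves the positivity of $\Pi$. Where $X\leq X_c$, positivity follows from \eqref{Piint}.

Formula \eqref{Piint} also gives $\Pi=O(X/Z)$ as $\eta\to\infty$. Hence $Y\sim X/\nu$, $\dot X/X\to-\alpha$ and $\dot Z/Z\to\alpha$. Substituting $s=\eta+s'/Z(\eta)$ in \eqref{Piint}, we obtain by dominated convergence that $Z\Pi/X\to(m+1)X_c/\nu$. Finally, $ZX=V-P\to V_\infty-\alpha$. This limit is positive, because $ZX=Vq$ and $q$ is positive and increasing.
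\end{proof}

\begin{proposition}\label{prop.uniq}
There is at most one profile of order zero.
\end{proposition}
\begin{proof}
Suppose that $a_1>a_2$ both give such profiles. Along both orbits $D$ increases from $0$ to $\alpha$, and we take it as independent variable. By \eqref{P}, \eqref{V} and \eqref{syst},
\begin{align}
\frac{d\ln V}{dD}&=\frac{cX}{UDY}+\frac{m-1}U,\label{u1}\\
\frac{dY}{dD}&=\mathcal F(D,Y,V):=\frac{(1+Y)[cX-(b+mX)Y]-(X-\nu Y)[V-D(1+Y)]/X}{UDY}.\label{u2}
\end{align}
As $D\to0$ we have $Y_i\to2/N$ and $V_i/D\to(1+2/N)/(1-1/a_i)$. Thus $V_2/V_1$ tends to a limit larger than one. The difference $\delta=Y_1-Y_2$ solves
$$
\frac{d\delta}{dD}=\Gamma(D)\,\delta+\frac{\Pi_2}{XUDY_2}\,(V_2-V_1),\qquad \delta(0+)=0,
$$
where $\Gamma$ is the mean of $\partial_Y\mathcal F(D,\cdot,V_1)$ between $Y_2$ and $Y_1$. At $(D,Y,V)=(0,2/N,0)$ the numerator in \eqref{u2} vanishes and its $Y$-derivative equals $-(N+2)$. Hence $\Gamma<0$ for small $D$.

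Since $\Pi_2>0$, variation of constants from $D=0$ shows that $\delta>0$ as long as $V_2>V_1$. By \eqref{u1}, $V_2/V_1$ increases as long as $\delta>0$. Both inequalities therefore persist on $(0,\alpha)$, and $V_{2,\infty}>V_{1,\infty}$. But $\delta>0$ means $\Pi_1<\Pi_2$, so \eqref{Pilim} gives $V_{2,\infty}\leq V_{1,\infty}$, a contradiction.
\end{proof}

We can now treat the remaining case of existence.

\begin{proposition}\label{prop.node}
If $m\leq m_{JL}$ and $\mu_1>\alpha$, there is a profile of order zero.
\end{proposition}
\begin{proof}
By Proposition \ref{prop.shoot} it suffices to exclude that $n(a)=0$ for all $a$. If this were so, then $X>0$ on the orbit of $\Phi$. On that orbit $X=O(e^{-\lambda\eta})$ for some $\lambda>\alpha$. Since $-\dot X/X=UDY/X$ and $UD\to\nu\alpha$, we have $\Pi<0$ at arbitrarily large $\eta$. Also $p(\alpha)>0$, so $X_c>0$.

Hence for large $a$ the orbit of $f_a$ enters the region $\{0<X<X_c,\ \Pi<0\}$. There $Y>0$ and $X$ decreases. By \eqref{Pi} and $n(a)=0$, the orbit never leaves this region. This excludes case (A), in which $Y\to-1$, and case (B). So $f_a$ is a profile of order zero with $\Pi<0$ somewhere, contradicting Lemma \ref{lem.Pi}.
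\end{proof}

\section{Non-existence. Proofs of Theorems \ref{th.exist} and \ref{th.non}}\label{sec.non}

\subsection{The range $m\geq m_s$}

\begin{proposition}\label{prop.sub}
If $m\geq m_s$, every profile has order zero.
\end{proposition}
\begin{proof}
Here $b\leq0$. Consider a profile of positive order and let $K=\ln\frac{NV}{(N+2)D}$. By \eqref{P} and \eqref{start},
\begin{equation}\label{K0}
1+Y=\frac{N+2}N\,e^K(1-q),\qquad K(-\infty)=-\ln(1-1/a)>0 .
\end{equation}
Using \eqref{V}, \eqref{K0} and $b+mX=N-mD$, we find
$$
\dot K=cX-(b+mX)Y=\frac{N+2}N\Big[(m-m_s)D+(b+mX)qe^K+(b+mX)(1-e^K)\Big].
$$
On the first arc, $X$ decreases from $\alpha$ to $0$. While $X\geq-b/m$ we have $(b+mX)q\geq0$, so the second expression shows that $K$ stays positive. While $0\leq X\leq-b/m$, the first expression gives $\dot K\geq0$, since $Y>0$. After the first zero of $X$ we have again $(b+mX)q\geq0$, so $K>0$ as long as $X\leq0$.

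In this last stage $q\leq0$, and \eqref{K0} gives $Y>2/N$. Thus $X$ keeps decreasing for all later times. This contradicts $X\to0$.
\end{proof}

\subsection{A Riccati equation. Proof of Theorem \ref{th.non}}

In the rest of this section $m\leq m_{JL}$. Then $N\geq11$, $2<b<N$, and $c\nu<b$ by \eqref{const}. Set $k=\mu_1/\alpha$ and $k_+=\mu_2/\alpha$. Where $Y>0$, define
$$
\chi=\frac X{\nu Y},\qquad \tau=\frac{\nu Z-2(b-1)Y}\alpha .
$$
Insert $UD=\nu\alpha+(2-b)X-X^2$ in \eqref{syst}. For $\varrho=1/\chi$ this gives
$$
\dot\varrho=\alpha\varrho^2-b\varrho+c\nu+\nu Z(\varrho-1)-Y\big[2(m-1)\nu+2(b-1)\varrho+(m+1)\nu Y\big].
$$
In terms of $\chi$ and $\tau$, and also across the zeros of $X$, this is
\begin{equation}\label{Ric}
\dot\chi=-\alpha R(\tau,\chi)+Y\chi^2\big[2(b-1)+2(m-1)\nu+(m+1)\nu Y\big],
\end{equation}
where
$$
R(\tau,\chi)=(1-k\chi)(1-k_+\chi)+\tau\chi(1-\chi).
$$
The correction $-2(b-1)Y$ in $\tau$ is what gives the last term of \eqref{Ric} a sign. Since $\mu_1\mu_2=2\nu$ and $\mu_2<b<N$,
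\begin{equation}\label{chi0}
\chi(-\infty)=\frac{N\alpha}{2\nu}=\frac N{\mu_2k}>\frac1k .
\end{equation}

\begin{proof}[Proof of Theorem \ref{th.non}]
By Lemma \ref{lem.gap}, $k\leq1$. Suppose that a profile exists. On its first arc $Y>0$. At a point of this arc with $\chi=1/k\geq1$, equation \eqref{Ric} gives
$$
\dot\chi\geq-2(b-1)Y\chi(\chi-1)+2(b-1)Y\chi^2>0 .
$$
So $\chi>1/k$ on the whole first arc, by \eqref{chi0}. At a first zero of $X$ we would have $Y>0$ and $\chi=0$. Hence the profile has order zero. By \eqref{Pilim}, $\chi\to1$, which forces $k=1$. But then $p(\alpha)=0$ and $X_c=0$, contrary to Lemma \ref{lem.Pi}.
\end{proof}

\subsection{Comparison with Kummer's function}

For $k>1$ we compare $\chi$ with a solution of the unperturbed Riccati equation. Let $\tau_*=kk_+=c\nu/\alpha$, and note that $\tau_*<b/\alpha=k+k_+$.

\begin{lemma}\label{lem.Kummer}
If $k>1$, there is a smooth function $\theta$ on $[0,\tau_*]$ such that
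$$
\tau\theta'=-R(\tau,\theta),\qquad \theta(0)=1/k,\qquad \theta'<0 .
$$
\end{lemma}
\begin{proof}
\textbf{Step 1: $k\leq1.79$.} Let $s=\mu_1-2$ and $s_+=\mu_2-2$. If $s\leq1$, then $k\leq3/2$ since $\alpha>2$. Let $s\geq1$. From $p(2)=2\alpha$ and $p(1)=N-1\geq10$ we get
$$
k=\frac{2(s+2)}{ss_+},\qquad s_+\geq\max\left\{s,\frac{9-s}{1+s}\right\}.
$$
For $s\geq2.17$, this gives $k\leq2(s+2)/s^2<1.78$. For $1\leq s\leq2.17$ it suffices that $2(s+1)(s+2)\leq1.79\,s(9-s)$, that is, $3.79s^2-10.11s+4\leq0$. This convex polynomial is negative at both endpoints.

\textbf{Step 2: a positivity property.} Let $\gamma=1+k_+-k\geq1$ and consider Kummer's function
$$
M(\tau)=\sum_{i\geq0}\frac{(1-k)_i}{(\gamma)_i\,i!}\,\tau^i,\qquad H=kM-\tau M',
$$
where $(\cdot)_i$ is the rising factorial. We claim that $H>0$ on $[0,\tau_*]$. Put $\delta=k-1\in(0,0.79]$ and $\tau=\gamma y$, so that $0\leq y\leq kk_+/\gamma\leq k^2$. All coefficients of $H$ of degree at least two are positive, and $\gamma^i/(\gamma)_i\geq1/i!$. Hence
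$$
H\geq k-\delta^2y+\frac{\delta(1-\delta)^2}4\,y^2+\frac{\delta(1-\delta)(2-\delta)^2}{36}\,y^3 .
$$
There is nothing to prove unless $\delta^2y\geq k$. In that case $\delta^2k\geq1$, so $\delta\in[0.75,0.79]$, and $y\geq k/\delta^2>2.8$. The last two coefficients decrease with $\delta$ on this interval, so the last two terms exceed $0.024y$ and $0.052y$. On the other hand $\delta^2y-k\leq(\delta^2-1/k)y<0.066y$. The claim follows.

\textbf{Step 3: conclusion.} With $\vartheta=\tau\,d/d\tau$, the function $\varphi=\tau^{-k}M$ solves
$$
(\vartheta+k)(\vartheta+k_+)\varphi=\tau(\vartheta+1)\varphi .
$$
Hence $\theta=-\varphi/\vartheta\varphi=M/H$ solves the Riccati equation on $[0,\tau_*]$, with $\theta(0)=1/k$ and $\theta'(0)=-\delta/(\gamma k^2)<0$. At a first zero of $\theta'$ we would have $\theta<1$, $R=0$ and $\theta''\geq0$. If $\theta\leq0$ there, then
$$
R=1-(k+k_+-\tau)\theta+(\tau_*-\tau)\theta^2>0 .
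$$
If $0<\theta<1$ there, then $\tau\theta''=-\theta(1-\theta)<0$. Both cases are impossible.
\end{proof}

\begin{proposition}\label{prop.super}
If $m\leq m_{JL}$ and $\mu_1>\alpha$, every profile has order zero.
\end{proposition}
\begin{proof}
Consider a profile of positive order. By Lemma \ref{lem.arc}, $Y>0$ up to and including the first zero of $X$. Since $X\to0$, the function $Y$ has a first zero $\eta_2$, and $X(\eta_2)<0$. By \eqref{flow}, $Z(\eta_2)\leq c$. On $(-\infty,\eta_2)$ the function $Z$ increases, so
\begin{equation}\label{s1}
Y>0,\qquad Z<c,\qquad \tau<\tau_*,\qquad\text{and}\qquad \chi\to-\infty\ \text{ as }\eta\to\eta_2 .
\end{equation}

\textbf{Step 1: on this interval, $\dot\tau>\alpha\tau$ whenever $\chi\leq1$ and $\tau\geq0$.} From \eqref{syst},
\begin{align*}
\alpha(\dot\tau-\alpha\tau)&=\nu Z[mDY-(m-1)X]+2(b-1)(\alpha Y-\dot Y),\\
\dot Y&=X(c-Z)-Y\big[b-\nu Z+bY+X(2(m-1)+mY)\big].
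\end{align*}
Note that $\alpha+b-c\nu=2+(m-1)\nu$. If $0\leq X\leq\nu Y$, then $\dot Y\leq(c\nu-b)Y$. Since $\nu Z<c\nu<2(b-1)$, we obtain
$$
\alpha(\dot\tau-\alpha\tau)\geq2(b-1)Y\big[-(m-1)\nu+2+(m-1)\nu\big]>0 .
$$
If $X<0$, then
$$
\alpha Y-\dot Y\geq Y\big[2+(m-1)\nu-|X|(2(m-1)+mY)\big].
$$
Using $\nu Z\geq2(b-1)Y$, $D>|X|$ and $|X|<\nu$, we obtain
$$
\alpha(\dot\tau-\alpha\tau)\geq2(b-1)Y\big[2+(m-1)(\nu-|X|)\big]>0 .
$$

\textbf{Step 2: the barrier.} Extend $\theta$ by $1/k$ for $\tau\leq0$. By \eqref{chi0}, $\chi>\theta(\tau)$ near $\eta=-\infty$. Since $\theta$ is bounded, \eqref{s1} yields a first point where $\chi=\theta(\tau)$, and there $\chi<1$. If $\tau>0$ at this point, then \eqref{Ric} and Step 1 give
$$
\frac d{d\eta}\big(\chi-\theta(\tau)\big)\geq-\theta'(\tau)(\dot\tau-\alpha\tau)>0,
$$
which is impossible. If $\tau\leq0$, then $\tau<0$ just before this point (for $\tau=0$ use Step 1). So $\chi$ reaches $1/k$ from above, whereas \eqref{Ric} gives $\dot\chi>0$. This is again impossible.
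\end{proof}

\begin{proof}[Proof of Theorem \ref{th.exist}]
Existence and multiplicity for $m>m_{JL}$ were shown at the end of Section \ref{sec.exist}. Existence for $m\leq m_{JL}$ follows from Lemma \ref{lem.gap} and Proposition \ref{prop.node}. The uniqueness statements are Propositions \ref{prop.uniq}, \ref{prop.sub} and \ref{prop.super}. The decay is given by Lemma \ref{lem.tail}.
\end{proof}

\section{General solutions. Proof of Theorem \ref{th.dyn}}\label{sec.dyn}

\subsection{Intersections and limits}

For a radial solution put $r=|x|$ and $w(r,t)=\int_0^1s^{N-1}u(sr,t)\,ds$. Then $\nabla v=-xw$. We call $r^Nw$ the mass in $B_r$. Where $u>0$,
\begin{equation}\label{PDE}
w_t=u^{m-1}\Delta_{N+2}w+uw,\qquad u=Nw+rw_r,\qquad \Delta_{N+2}w=u_r/r .
\end{equation}
If $u_r\leq0$, it follows that
\begin{equation}\label{ineq}
u\leq Nw,\qquad w_t\leq Nw^2 .
\end{equation}
The scaling $u\mapsto\lambda u(\lambda^\beta x,\lambda t)$ preserves \eqref{eq1} and multiplies the mass by $\lambda^{-\kappa}$. We use three known results.
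\begin{itemize}
\item[(R1)] Bounded non-negative weak solutions of the porous medium equation with a bounded drift have an interior modulus of continuity. It is valid up to the top of the cylinder and depends only on the bounds and the distance to the parabolic boundary \cite{DB83}; compare \cite[Theorem 3.1]{KY12}. By Schauder theory, our solutions are then smooth where positive, with local estimates depending on the upper and lower bounds.
\item[(R2)] Smooth solutions of parabolic equations with analytic nonlinearity are analytic in space \cite{Fr58}. This applies to \eqref{PDE}, seen as an equation in $\real^{N+2}$, where $u>0$.
\item[(R3)] Let $d$ solve a linear uniformly parabolic equation with smooth coefficients, on an interval or radially in a ball, and let $d\neq0$ on the lateral boundary. The number of sign changes of $d(\cdot,t)$ is finite and non-increasing. If $d=d_r=0$ at some point at time $t_0$, this number is strictly smaller after $t_0$ than before \cite{An88,CP96}. (The radial case is reduced to the form in \cite{CP96} by a change of the radial variable and multiplication by a positive function.)
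\end{itemize}
From now on $u$ is a radially non-increasing blow-up solution of total mass $\mathcal M$, and $A(t)=u(0,t)$. The first lemma shows that free boundaries do not disturb the intersection count.

\begin{lemma}\label{lem.zero}
Let $\rho$ be positive and continuous on $[t_0,T)$, with $t_0>0$. Let $\tilde u\geq0$ be radial and continuous on $\{r\leq\rho(t)\}$. Assume that $\{\tilde u(\cdot,t)>0\}$ is an interval containing $0$, and that $\tilde u$ is a smooth solution of \eqref{PDE} where positive. Put $d=w-\tilde w$, and suppose that, for a fixed $\epsilon\in\{-1,1\}$,
\begin{itemize}
\item[(i)] $u+\tilde u>0$ at every zero of $d$;
\item[(ii)] $\epsilon(u-\tilde u)>0$ at every zero of $d$ with $r=\rho(t)$.
\end{itemize}
Extend $d$ by $\epsilon$ for $r>\rho(t)$, and let $\mathcal Z(t)$ be its number of sign changes. Then $\mathcal Z$ is finite and non-increasing, and it drops across every time $t>t_0$ with $A(t)=\tilde u(0,t)$.
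\end{lemma}
\begin{proof}
At a zero of $d$ we have $rd_r=u-\tilde u$. Thus, at a fixed time, a zero at which $u\neq\tilde u$ is simple. By continuity of $d$ and $d_r$, it accounts for exactly one sign change at all nearby times. By (ii) this includes a zero at $r=\rho(t)$.

At any other zero $u=\tilde u>0$ and $r<\rho(t)$. Such a zero is isolated. Otherwise (R2) would give $u\equiv\tilde u$ from the origin up to a common zero of both functions or up to $\rho(t)$, against (i) or (ii). Near such a zero, $d$ solves
$$
d_t=u^{m-1}\Delta_{N+2}d+\left(\frac{u^{m-1}-\tilde u^{m-1}}{u-\tilde u}\,\Delta_{N+2}\tilde w+\tilde w\right)(Nd+rd_r)+ud,
$$
and (R3) applies in a small cylinder. Adding the contributions of the finitely many zeros proves the lemma.
\end{proof}

The second lemma identifies limits from their values at the origin.

\begin{lemma}\label{lem.limit}
Let $u_i$ be bounded on compact time intervals, radially non-increasing weak solutions of \eqref{eq1} on an open time interval $J$. Let $\tilde u$ be either $\Phi$ or $(-t)^{-1}f_a(r(-t)^{-\beta})$ with $a\geq1$. If $u_i(0,\cdot)\to\tilde u(0,\cdot)$ locally uniformly in $J$, then $u_i\to\tilde u$ locally uniformly in $\real^N\times J$, and smoothly where $\tilde u>0$. In the second case, either $a=1$ or $f_a$ is a profile.
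\end{lemma}
\begin{proof}
By (R1), every subsequence has a further subsequence converging to a continuous, radially non-increasing distributional solution $\bar u$, smoothly where $\bar u>0$. Write \eqref{PDE} as $\Delta_{N+2}w=u^{1-m}(w_t-uw)$. This determines recursively all Taylor coefficients of $w$ at $r=0$ from the function $w(0,\cdot)$. By (R2) and continuity, $\bar u(\cdot,t)=\tilde u(\cdot,t)$ on the whole interval where $\tilde u(\cdot,t)$ is defined and positive. If $\tilde u$ reaches zero, then $\bar u$ vanishes beyond that point.

For $\tilde u$ self-similar, case (A) is excluded by the monotonicity of $\bar u$. In case (B), $\bar u$ would be a compactly supported solution with non-constant mass $C(-t)^\kappa$, which is impossible.
\end{proof}

\subsection{Proof of Theorem \ref{th.dyn}}

\noindent\textbf{Step 1: $(T-t)A(t)$ has a limit $\ell\in[1,\infty]$.} By \eqref{ineq}, $A'\leq A^2$, so $(T-t)A(t)\geq1$. Fix $a>1$ and apply Lemma \ref{lem.zero} to the function $\tilde u$ given by \eqref{SSS} with $f=f_a$, choosing $\rho$ as follows.

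In case (A), take $\rho=\bar\xi(T-t)^\beta$. At a zero on this curve $u\leq Nw=N\tilde w<\tilde u$, so we may take $\epsilon=-1$.

In case (B), take $\rho=\xi_a(T-t)^\beta$. At a zero on this curve the mass of $u$ in $B_\rho$ is $C(T-t)^\kappa<\mathcal M$, provided $t_0$ is close to $T$. Hence $u>0=\tilde u$ there, and $\epsilon=1$.

If $f_a$ is a profile, it has infinite mass. Choose $\rho$ so that $\tilde u$ has mass $2\mathcal M$ in $B_\rho$. Then $d$ does not vanish at $r=\rho$.

In all cases $(T-t)A(t)$ takes the value $a$ only finitely many times near $T$. Since $a>1$ is arbitrary, the limit exists.

\medskip

\noindent\textbf{Step 2: if $\ell<\infty$, then $f_\ell$ is a profile.} Let $u_\lambda(x,t)=\lambda u(\lambda^\beta x,T+\lambda t)$. By Lemma \ref{lem.limit},
\begin{equation}\label{micro}
u_\lambda\to\tilde u:=(-t)^{-1}f_\ell(r(-t)^{-\beta})\qquad\text{in }C^\infty_{\rm loc}(\real^N\times(-\infty,0))\text{ as }\lambda\to0,
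\end{equation}
and it remains to exclude $\ell=1$.

Let $F=(T-t)u$ and $W=(T-t)w$, as functions of $\xi$ and $s=-\ln(T-t)$. If $\ell=1$, then $F\to1$ and $W\to1/N$ locally smoothly as $s\to\infty$. So $z=-W_\xi/\xi\geq0$ tends to zero locally uniformly. Differentiating \eqref{PDE} gives
\begin{equation}\label{z}
z_s=F^{m-1}\Delta_{N+4}z+\Big(W+(m-1)F^{m-2}\frac{F_\xi}\xi\Big)\big((N+2)z+\xi z_\xi\big)+(F-1)z-\beta(2z+\xi z_\xi).
\end{equation}
We regard this as a linear equation for $z$. Its coefficients converge locally uniformly to those of $\mathcal L+\lambda_0$, see \eqref{L}. Let $\zeta=\zeta_{\lambda_0/4}$ and let $R$ be its first zero. Then
$$
(\mathcal L+\lambda_0)\zeta^2=2(\zeta')^2+\tfrac12\lambda_0\zeta^2>0\qquad\text{on }[0,R].
$$
So $\zeta^2$ is a subsolution of \eqref{z} on $[0,R]$ for all $s\geq s_0$, if $s_0$ is large. By (R2), continuity and the finiteness of the mass, $u(\cdot,t)$ is never constant near the origin. The strong maximum principle therefore gives $z(\cdot,s_0)>0$ on $[0,R]$. By comparison, $z\geq\delta\zeta^2$ for some $\delta>0$ and all $s\geq s_0$. This contradicts $z\to0$.

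\medskip

\noindent\textbf{Step 3: if $\ell<\infty$, then \eqref{conv} holds.} Let $w_\lambda$ be the averaged mass of $u_\lambda$. Since $f_\ell\to0$ at infinity, \eqref{micro} yields $K$ such that $Nw_\lambda(K,-1)\leq1/2$ for small $\lambda$. The total mass of $u_\lambda$ tends to infinity, so for small $\lambda$ we have $u_\lambda(K,t)>0$ as long as $Nw_\lambda(K,t)\leq2$. Integrating \eqref{ineq} then gives $Nw_\lambda(K,t)\leq1$ for $-1\leq t<0$. Hence $u_\lambda\leq Nw_\lambda\leq1$ for $r\geq K$ and these times.

By (R1), the convergence \eqref{micro} is therefore uniform on
$$
\Sigma=\big([0,2K]\times\{-1\}\big)\cup\big(\{2K\}\times[-1,0)\big).
$$
By Lemma \ref{lem.tail}, $\tilde u$ is bounded away from zero on $\Sigma$, so $u_\lambda/\tilde u\to1$ uniformly there. Every point close to $(0,T)$ with $t<T$ has the form $(\lambda^\beta r',T+\lambda t')$ with $(r',t')\in\Sigma$ and $\lambda$ small. This proves \eqref{conv}.

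\medskip

\noindent\textbf{Step 4: intersections with steady states for $m>m_{JL}$.} Fix $t_0\in(0,T)$. We apply Lemma \ref{lem.zero} to $\tilde u=\Phi_\lambda:=\lambda\Phi(\lambda^\beta r)$ and show that the count satisfies $\mathcal Z_\lambda(t_0)\leq\mathcal Z_0$ for all large $\lambda$, with $\mathcal Z_0$ independent of $\lambda$.

Let $m\geq m_s$. Let $B_{\rho(t)}$ be the ball containing half of the mass of $u(t)$, so that $u>0$ on its closure. By (S1) the mass of $\Phi_\lambda$ tends to zero. Hence $d>0$ for $r\geq\rho(t)$ when $\lambda$ is large, and we take $\epsilon=1$. At the zeros of $d(\cdot,t_0)$, the value $\tilde w=\lambda w_\Phi(\lambda^\beta r)$ is bounded. So $\lambda^\beta r\to\infty$ and $\tilde u/\tilde w\to0$ at these zeros, uniformly as $\lambda\to\infty$. But $u/w$ is bounded below on $[0,\rho(t_0)]$ at time $t_0$. Thus $d_r>0$ at every zero, and we may take $\mathcal Z_0=1$.

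Let $m_{JL}<m<m_s$. By (S2), $\tilde w\to w_*:=C_*r^{-\alpha}$ in $C^\infty_{\rm loc}(0,\infty)$ as $\lambda\to\infty$. Fix $\rho$ with $\rho^Nw_*(\rho)=2\mathcal M$, so that $d<0$ at $r=\rho$ for large $\lambda$. Fix also $\delta\in(0,\rho)$ with $w_*(\delta)>w(0,t_0)$. Since $\tilde w$ decreases, $d(\cdot,t_0)<0$ on $[0,\delta]$ for large $\lambda$. The zeros of $w(\cdot,t_0)-w_*$ in $[\delta,\rho]$ are simple where $u=0$, and of finite order where $u>0$, by (R2). By Rolle's theorem, for large $\lambda$ the number of zeros of $d(\cdot,t_0)$ is at most the sum of these orders.

\medskip

\noindent\textbf{Step 5: $\ell<\infty$ if $m>m_{JL}$.} Suppose that $\ell=\infty$, that is, $h:=1/A=o(T-t)$. By Step 4, $h$ takes each small value at most $\mathcal Z_0$ times in $(t_0,T)$. Hence, for $t$ close to $T$,
$$
\int_t^T|h'|\leq\mathcal Z_0\sup_{[t,T)}h=o(T-t).
$$
Starting close to $T$, define $t_{i+1}=t_i+h_i$ with $h_i=h(t_i)$. Then $t_i$ increases to $T$, and $\sum_{j\geq i}h_j=T-t_i$. It follows that $\int_{t_i}^{t_i+h_i}|h'|=o(h_i)$ along a subsequence. The solutions
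$$
u_i(x,t)=h_iu(h_i^\beta x,t_i+h_it),\qquad 0<t<1,
$$
then satisfy $u_i(0,t)\to1$ uniformly. By Lemma \ref{lem.limit}, $u_i\to\Phi$. The same scaling maps $\Phi_{\lambda/h_i}$ to $\Phi_\lambda$.

If $m\geq m_s$, fix $\lambda<1$. For large $i$, the function $A$ has taken the value $\lambda/h_i$ in $(t_0,t_i)$. So $\mathcal Z_{\lambda/h_i}=0$ after $t_i$, and the mass of $u$ in every ball is at least that of $\Phi_{\lambda/h_i}$. In the limit, the mass of $\Phi$ in every ball is at least that of $\Phi_\lambda$. This is false, since the ratio of their total masses is $\lambda^\kappa<1$.

If $m_{JL}<m<m_s$, we find in the limit that $w_\Phi-w_{\Phi_\lambda}$ has at most $\mathcal Z_0$ sign changes for every $\lambda>0$. Letting $\lambda\to\infty$, the same is true of $w_\Phi-w_*$. However, $(r^\alpha w_\Phi)^c=D(1+Y)U^{m-1}$ is a function of $(X,Y)$ with non-zero differential at the origin, and the orbit of $\Phi$ spirals into the origin. Hence $w_\Phi-w_*$ changes sign infinitely often, a contradiction.

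\medskip

Steps 1--3 prove the alternative in Theorem \ref{th.dyn}, and Step 5 proves the first item. The second item follows from Theorem \ref{th.exist}, and the third from Theorem \ref{th.non}. \qed

\begin{thebibliography}{99}

\bibitem{An88} S. Angenent, The zero set of a solution of a parabolic equation, \emph{J. Reine Angew. Math.} 390 (1988), 79--96.

\bibitem{BRB} J. Bedrossian, N. Rodr\'iguez and A. L. Bertozzi, Local and global well-posedness for aggregation equations and Patlak--Keller--Segel models with degenerate diffusion, \emph{Nonlinearity} 24 (2011), 1683--1714.

\bibitem{BL12} A. Blanchet and Ph. Lauren\c{c}ot, Finite mass self-similar blowing-up solutions of a chemotaxis system with non-linear diffusion, \emph{Commun. Pure Appl. Anal.} 11 (2012), 47--60.

\bibitem{BCKSV} M. P. Brenner, P. Constantin, L. P. Kadanoff, A. Schenkel and S. C. Venkataramani, Diffusion, attraction and collapse, \emph{Nonlinearity} 12 (1999), 1071--1098.

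\bibitem{CS26} L. D. Chabi and Ph. Souplet, Sharp macroscopic blow-up behavior for the parabolic-elliptic Keller--Segel system in dimensions $n\geq3$, arXiv:2601.14469.

\bibitem{CS04} P.-H. Chavanis and C. Sire, Anomalous diffusion and collapse of self-gravitating Langevin particles in $D$ dimensions, \emph{Phys. Rev. E} 69 (2004), 016116.

\bibitem{CP96} X.-Y. Chen and P. Pol\'a\v{c}ik, Asymptotic periodicity of positive solutions of reaction diffusion equations on a ball, \emph{J. Reine Angew. Math.} 472 (1996), 17--51.

\bibitem{DB83} E. DiBenedetto, Continuity of weak solutions to a general porous medium equation, \emph{Indiana Univ. Math. J.} 32 (1983), 83--118.

\bibitem{Fr58} A. Friedman, On the regularity of the solutions of nonlinear elliptic and parabolic systems of partial differential equations, \emph{J. Math. Mech.} 7 (1958), 43--59.

\bibitem{GMS} Y. Giga, N. Mizoguchi and T. Senba, Asymptotic behavior of type I blowup solutions to a parabolic-elliptic system of drift-diffusion type, \emph{Arch. Ration. Mech. Anal.} 201 (2011), 549--573.

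\bibitem{HMV} M. A. Herrero, E. Medina and J. J. L. Vel\'azquez, Self-similar blow-up for a reaction-diffusion system, \emph{J. Comput. Appl. Math.} 97 (1998), 99--119.

\bibitem{IS24} R. G. Iagar and A. S\'anchez, Existence and multiplicity of blow-up profiles for a quasilinear diffusion equation with source, arXiv:2404.10504.

\bibitem{JL73} D. D. Joseph and T. S. Lundgren, Quasilinear Dirichlet problems driven by positive sources, \emph{Arch. Ration. Mech. Anal.} 49 (1973), 241--269.

\bibitem{KY12} I. Kim and Y. Yao, The Patlak--Keller--Segel model and its variations: properties of solutions via maximum principle, \emph{SIAM J. Math. Anal.} 44 (2012), 568--602.

\bibitem{Le90} L. A. Lepin, Self-similar solutions of a semilinear heat equation, \emph{Mat. Model.} 2 (1990), 63--74.

\bibitem{MM04} H. Matano and F. Merle, On nonexistence of type II blowup for a supercritical nonlinear heat equation, \emph{Comm. Pure Appl. Math.} 57 (2004), 1494--1541.

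\bibitem{MS11} N. Mizoguchi and T. Senba, A sufficient condition for type I blowup in a parabolic-elliptic system, \emph{J. Differential Equations} 250 (2011), 182--203.

\bibitem{NWZ} V. T. Nguyen, Z.-A. Wang and K. Zhang, Infinitely many self-similar blow-up profiles for the Keller--Segel system in dimensions 3 to 9, arXiv:2503.02263.

\bibitem{QS} P. Quittner and Ph. Souplet, \emph{Superlinear Parabolic Problems}, 2nd ed., Birkh\"auser, 2019.

\bibitem{Se05} T. Senba, Blowup behavior of radial solutions to J\"ager--Luckhaus system in high dimensional domains, \emph{Funkcial. Ekvac.} 48 (2005), 247--271.

\bibitem{Su06} Y. Sugiyama, Global existence in sub-critical cases and finite time blow-up in super-critical cases to degenerate Keller--Segel systems, \emph{Differential Integral Equations} 19 (2006), 841--876.

\bibitem{XZM} Y. Xiong, S. Zhou and C. Mu, Blow-up profiles for the parabolic-elliptic Keller--Segel--Patlak system with nonlinear sensitivity in dimensions $n\geq3$, arXiv:2612.43196.

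\bibitem{YB13} Y. Yao and A. L. Bertozzi, Blow-up dynamics for the aggregation equation with degenerate diffusion, \emph{Phys. D} 260 (2013), 77--89.

\end{thebibliography}

\end{document}
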